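\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
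\newcommand{\rd}{\,\mathrm d}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Simple central zeros for unitary groups]{Simple central zeros of standard $L$-functions of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study families of automorphic forms of growing level on totally definite unitary groups of arbitrary even rank, and prove that the standard $L$-function has a simple zero at the center for a positive proportion of the forms. Under the hypothesis on Galois representations made in the arithmetic inner product formula of Li and Liu, it follows that the ranks of Chow groups of certain unitary Shimura varieties, in every odd dimension, grow at least as fast as the volume.
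\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a CM extension of number fields, $\A$ the ring of adeles of $F$, and $n=2r$ a positive even integer. Let $W$ be a skew-hermitian space over $E$ of dimension $n$ whose unitary group $G$ is compact at all archimedean places. An automorphic representation $\pi$ of $G(\A)$ has a complete standard $L$-function $L(s,\pi)$, of degree $n$ over $E$, defined by the doubling method \cite{GPR,LR05,Yam14}. We write $\ord(\pi)$ for its order of vanishing at $s=\frac12$.

Fix a lattice $\Lambda\subseteq W$ and a finite set $S_0$ of places of $F$, containing the archimedean and the $2$-adic ones, outside which $E/F$ is unramified and $\Lambda$ is self-dual. Let $K_v\subseteq G(F_v)$ be the stabilizer of $\Lambda_v$. For each $v\in S_0$, fix a nonzero self-adjoint idempotent $e_v$ in the Hecke algebra of $G(F_v)$; for archimedean $v$ it is a finite sum of matrix coefficients.

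Let $\Sigma$ be either empty or a set $\{\fp\}$, where $\fp\notin S_0$ is inert in $E$, and put $S\coloneqq S_0\cup\Sigma$. In the second case, take an Iwahori subgroup $I\subseteq K_\fp$. The algebra $\C[I\backslash K_\fp/I]$ has a character $\kappa^-$ whose value is $q_\fp^2$ on the generators attached to the short simple roots and $-1$ on the generator attached to the long one. Let $e_\fp$ be its idempotent. Following \cite[Definition~5.3]{Liu22}, we call an irreducible representation $\pi_\fp$ \emph{almost unramified} if $\pi_\fp(e_\fp)\neq0$ and $q_\fp^{\pm1}$ occurs in its Satake parameter. For $r=1$, this is the Steinberg representation.

The level that varies is $\fn=\fq^k$, where $\fq\notin S$ splits in $E$ and $k\geq1$. Both $\fq$ and $k$ may vary, and we put $N\coloneqq\Nm\fn$. Let $\cA(\fn)$ be the space of functions in $L^2(G(F)\backslash G(\A))$ fixed by $e_v$ for $v\in S$, by the principal congruence subgroup $K_\fq(\fn)$, and by $K_v$ at the other places. Then $\dim\cA(\fn)\ll N^{n^2}$. Denote by $d_\fn(\pi)$ the dimension of the $\pi$-isotypic part of $\cA(\fn)$. Let $\cF(\fn)$ be the set of $\pi$ such that $d_\fn(\pi)>0$ and, if $\Sigma=\{\fp\}$, such that $\pi_\fp$ is almost unramified.

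We say that the data are \emph{unramified} if $E/F$ is unramified and $\Lambda$ is self-dual at all finite places, $e_v$ is the projector to the $G(F_v)$-invariants for archimedean $v$, and $e_v$ is the projector to the $K_v$-invariants for inert $v\in S_0$. Nothing is required of $e_v$ at split places.

\begin{theorem}\label{th:simple}
Suppose that the data are unramified and that $\Sigma=\{\fp\}$. There is a constant $c>0$ such that, whenever $N$ is large enough,
\[
\sum_{\pi\in\cF(\fn),\ \ord(\pi)=1}d_\fn(\pi)\geq cN^{n^2}.
\]
In particular, a positive proportion of the forms in an eigenbasis of $\cA(\fn)$ satisfy $L(\frac12,\pi)=0$ and $L'(\frac12,\pi)\neq0$.
\end{theorem}

We deduce this from the next result, in which the CM extension and the weight are arbitrary.

\begin{theorem}\label{th:general}
Let the data be arbitrary.
\begin{enumerate}
\item There is a constant $c>0$ such that, whenever $N$ is large enough,
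\[
\sum_{\pi\in\cF(\fn),\ \ord(\pi)\leq1}d_\fn(\pi)\geq cN^{n^2}.
\]
\item Suppose that for each nonsplit $v\in S_0$, either $e_v$ acts nontrivially on only one irreducible representation, or $v$ is inert, $\Lambda_v$ is self-dual and $e_v$ is the projector to the $K_v$-invariants. Then the root number on $\cF(\fn)$ is $(-1)^{|\Sigma|}\varepsilon_0$, for a sign $\varepsilon_0$ independent of $\Sigma$ and $\fn$. Thus the representations counted in \textup{(1)} have a simple central zero for one value of $|\Sigma|\in\{0,1\}$, and a nonzero central value for the other.
\end{enumerate}
\end{theorem}

Simple zeros produce algebraic cycles. Suppose that $E/F$ is unramified at all finite places and split at all $2$-adic places, and that $\fp$ is inert in $E$ and unramified over $\Q$. Let $V$ be the totally positive definite hermitian space over $\A_E$ of rank $n$ that is nonsplit at $\fp$ and at no other finite place. It is incoherent, and defines a system of projective Shimura varieties over $E$ of dimension $2r-1$ \cite{LL21}. Fix a split place $v_0$ and a sufficiently small principal congruence subgroup $U_{v_0}$ of $\GL_n(F_{v_0})$. Let $X_\fn$ be the variety whose level is $U_{v_0}$ at $v_0$, the principal congruence subgroup of level $\fn$ at $\fq\nmid 2v_0$, the stabilizer of an almost self-dual lattice at $\fp$, and the stabilizer of a self-dual lattice elsewhere. Here duality is taken with respect to the standard additive character of $\A_E$. Write $\CH^r(X_\fn)^0_\C$ for the complexified Chow group of homologically trivial cycles of codimension $r$.

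\begin{theorem}\label{th:chow}
Assume \cite[Hypothesis~6.6]{LL21} for representations with cuspidal base change. There is a constant $c>0$ such that, whenever $N$ is large enough,
\[
\dim\CH^r(X_\fn)^0_\C\geq c\vol(X_\fn(\C)).
\]
\end{theorem}

\begin{remark}
We comment on the statements and on earlier work.
\begin{enumerate}
\item For classical modular forms, a positive proportion of nonzero central values is due to Iwaniec and Sarnak \cite{IS00}, among others. A positive proportion of simple central zeros is due to Kowalski and Michel \cite{KM00} and VanderKam \cite{Van99}, who deduced that $\rank J_0(p)(\Q)\gg\dim J_0(p)$. Kowalski, Michel and VanderKam \cite{KMV02} treated values and derivatives for $\GL_2\times\GL_2$. Theorems \ref{th:simple} and \ref{th:chow} are analogues of these results in every even rank.

\item The results in higher rank that we know concern central values. See \cite{WW26} for mollified moments on $\GL_3$, and \cite{MRY,JN,Wen26} for quantitative nonvanishing on $\mathrm U(2,1)\times\mathrm U(1,1)$, $\GL_{n+1}\times\GL_n$ and $\mathrm{SO}_{n+1}\times\mathrm{SO}_n$. We know of no earlier positive proportion of nonzero central derivatives in unbounded rank.

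\item One may take $e_v$ in a supercuspidal Bernstein block at a split place. If $F\neq\Q$, every member of the family then has cuspidal base change to $\GL_n(\A_E)$ by \cite[Corollaire~5.3]{Lab11}. So our $L$-functions need not factor into standard $L$-functions of smaller rank.

\item Unramified data exist for every $n$ once $E/F$ is unramified at all finite places, because $[F:\Q]$ is then even. The fields $F=\Q(\sqrt{21})$ and $E=\Q(\sqrt{-3},\sqrt{-7})$ satisfy all the conditions above.

\item Theorems \ref{th:simple} and \ref{th:general} are unconditional. Theorem \ref{th:chow} is conditional on the stated hypothesis, which identifies the Galois representations in the middle cohomology of $X_\fn$ and is inherited from Li and Liu \cite{LL21,LL22}. Its proof also uses Raum's modularity theorem \cite{Rau26} and the endoscopic classification \cite{Mok15,KMSW}; see \cite{HD26} for the weighted fundamental lemma on which the latter depends.
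\end{enumerate}
\end{remark}

The proof runs as follows. A Siegel Eisenstein series on $\mathrm U(n,n)$, restricted to $G\times G$, is the kernel of an operator $\cK(s)$ on $\cA(\fn)$. For $\pi\in\cF(\fn)$, its $\pi$-component is divisible by $L(s+\frac12,\pi)$. We bound the rank of $\cK(0)$ or of $\cK'(0)$ from below by comparing the trace with the Hilbert--Schmidt norm. The level $\fn$ is created by translating a fixed Eisenstein series. The trace is then governed by the constant term, while the square of the Hilbert--Schmidt norm is dominated by the average of a product of two Eisenstein series over a full Hecke orbit. To isolate the forms that are almost unramified at $\fp$, we use the local section whose zeta integral was computed in \cite{Liu22}.

Several of the techniques are borrowed. The regularization of a product of two Eisenstein series goes back to Zagier \cite{Zag81} and Michel and Venkatesh \cite{MV10}; it is applied to second moments on $\GL_n\times\GL_n$ in \cite{Jan22,DJN26}. For $\mathrm U(1)$, second moments are studied through the equidistribution of CM points in \cite{Tem11}. The use of matrix coefficient bounds for Hecke orbits is from \cite{COU01}. We write the mollifier as a Fourier integral, as in \cite[Appendix~D]{GT10}.

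\subsubsection*{Notations and conventions}

\begin{itemize}
\item For a finite place $v$, we denote by $q_v$ the residue cardinality and by $\varpi_v$ a uniformizer. The quadratic character of $E/F$ is $\chi_{E/F}$. Epsilon factors are taken with respect to the standard additive character of $\A$.
\item We put $[H]\coloneqq H(F)\backslash H(\A)$ and give it volume $1$. For $v\notin S_0$, the group $K_v$ has volume $1$. Compact groups over which we average carry probability measures.
\item We write $\|g\|\geq1$ for the adelic height of $g$, and $\|\cK\|$ for the Hilbert--Schmidt norm of an operator $\cK$.
\item The letters $A$ and $\eta$ stand for a large and a small positive constant, which may change from line to line. They, and all implied constants, may depend on the fixed data but never on $\fq$ or $k$.
\end{itemize}

\section{Doubling zeta integrals and the kernel operator}\label{ss:kernel}

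In this section, we construct the operator $\cK(s)$ and describe it spectrally.

Let $W^-$ be $W$ with the opposite form. Let $G^\Box$ be the unitary group of $W\oplus W^-$, acting on the right, and $\iota\colon G\times G\to G^\Box$ the natural embedding. The diagonal $W^\Delta$ and the antidiagonal $W^\nabla$ are complementary Lagrangians. Let $P$ be the stabilizer of $W^\Delta$, and write its modulus character as $p\mapsto|p|^n$. For $t\in\A_E^\times$, let $m(t)\in P(\A)$ act by $t$ on $W^\nabla$ and by $\bar t^{-1}$ on $W^\Delta$; then $|m(t)|=|t|_E^n$. The element $\iota(g,g)$ lies in $P$, commutes with $m(t)$, and satisfies $|\iota(g,g)|=1$. Since $W$ is anisotropic,
\begin{equation}\label{eq:orbit}
G^\Box(F)=\coprod_{\gamma\in G(F)}P(F)\iota(\gamma,1).
\end{equation}

Fix a good maximal compact subgroup $K^\Box=\prod_vK^\Box_v$ of $G^\Box(\A)$, with $K_v^\Box=\iota(G(F_v)\times G(F_v))$ for archimedean $v$ and with $K^\Box_v$ the stabilizer of $\Lambda_v\oplus\Lambda_v$ for $v\notin S_0$. Extend $|\cdot|$ to a right $K^\Box$-invariant function on $G^\Box(\A)$. Let $\mathrm I(s)$ be the space of smooth $K^\Box$-finite functions $\phi$ with $\phi(px)=|p|^{r+s}\phi(x)$, and put $\phi^\flat(g)\coloneqq\phi(\iota(g,1))$. By a \emph{section} we mean an entire family $f^{(s)}\in\mathrm I(s)$ that involves finitely many $K^\Box$-types and is right invariant under $K^\Box_v$ for $v\notin S$. Local sections are defined in the same way, without the invariance condition.

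The series $\Eis(x,\phi)\coloneqq\sum_{\gamma\in P(F)\backslash G^\Box(F)}\phi(\gamma x)$ converges absolutely for $\phi\in\mathrm I(s)$ with $\RE s>r$. It continues meromorphically, with values in the space of functions of uniform moderate growth \cite[Theorem~2.3]{BL24}. Its poles in $\RE s\geq0$ lie in $\{1,\dots,r\}$, whatever the $K^\Box$-type \cite{Tan99}. The intertwining operator $M(s)\colon\mathrm I(s)\to\mathrm I(-s)$ is holomorphic at $0$. For a section $f$, we put
\[
f_+^{(s)}\coloneqq f^{(s)},\qquad f_-^{(s)}\coloneqq M(s)f^{(s)}.
\]

For a local section $f_v$ and an irreducible admissible representation $\pi_v$, let $Z(s,f_v,\pi_v)$ be the meromorphic continuation of $\int_{G(F_v)}f_v^{(s)\flat}(g)\pi_v(g)\rd g$. The quotient $Z(s,f_v,\pi_v)/L(s+\frac12,\pi_v)$ is holomorphic at $s=0$ by \cite[Theorem~5.2]{Yam14}. If $v\notin S_0$ and $f_v^{(s)}=|\cdot|^{r+s}$, then by \cite{GPR,Li92,LR05} the operator $Z(s,f_v,\pi_v)$ is the projector to $\pi_v^{K_v}$ multiplied by
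\begin{equation}\label{eq:unramified}
\frac{L(s+\frac12,\pi_v)}{b_v(s)},\qquad\text{where }b_v(s)\coloneqq\prod_{i=1}^nL(2s+i,\chi_{E/F,v}^i).
\end{equation}

\begin{lem}\label{le:almost}
Suppose that $\Sigma=\{\fp\}$. There are local sections $\ff_\fp,\ff_{1,\fp},\ff_{2,\fp}$ and a function $c(s)$, holomorphic at $0$, with the following properties. We have $\ff_\fp^{(0)}(1)\neq0$ and $e_\fp*\ff_\fp^{(s)\flat}*e_\fp=\ff_\fp^{(s)\flat}$. If $\pi_\fp$ is irreducible and unitary with $\pi_\fp(e_\fp)\neq0$, then $\pi_\fp(e_\fp)$ has rank one, and with $z(s)\coloneqq L(s+\frac12,\pi_\fp)/b_\fp(s)$:
\begin{enumerate}
\item if $\pi_\fp$ is almost unramified, then $Z(s,\ff_\fp,\pi_\fp)=c(s)z(s)\pi_\fp(e_\fp)$ and $\varepsilon(\frac12,\pi_\fp)=-1$;
\item otherwise, $Z(s,\ff_\fp,\pi_\fp)=(1-q_\fp^{-2s})c(s)z(s)\pi_\fp(e_\fp)$, and for $i=1$ or $i=2$ the operator $Z(s,\ff_{i,\fp},\pi_\fp)$ is $z(s)$ times an orthogonal projector of rank one.
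\end{enumerate}
\end{lem}

\begin{proof}
In the notation of \cite[Section~5]{Liu22}, take $\ff^{(s)}_\fp(x)\coloneqq\ff_{r,-}^{(s)}(\mathbf w_rx)$ and $c(s)\coloneqq c^r_-(s)$. The value at $1$ is a power of $-q_\fp$, and the invariance under $e_\fp$ follows from Lemmas 3.2 and 6.1 there. The representation $\pi_\fp$ is a constituent of an unramified principal series, with parameter $(\sigma_1,\dots,\sigma_r)$ say, in which $\kappa^-$ occurs once. By \cite[Proposition~5.6]{Liu22},
\[
Z(s,\ff_\fp,\pi_\fp)=\frac{c(s)}{b_\fp(s)}\cdot\frac{1-q_\fp^{-2s}}{\prod_{i=1}^r(1-q_\fp^{2\sigma_i-2s-1})(1-q_\fp^{-2\sigma_i-2s-1})}\cdot\pi_\fp(e_\fp).
\]
In case (1), the second fraction is $L(s+\frac12,\pi_\fp)$ and the root number is $-1$, by \cite[Theorem~5.8]{Liu22}. In case (2), \cite[Remark~5.9]{Liu22} says that this fraction is $(1-q_\fp^{-2s})L(s+\frac12,\pi_\fp)$, and that $\pi_\fp$ is spherical for one of the two classes of hyperspecial subgroups. These classes are exchanged by a similitude $t$ of $W_\fp$. We take $\ff^{(s)}_{1,\fp}\coloneqq|\cdot|^{r+s}$, let $\ff_{2,\fp}$ be its conjugate by $\iota(t,t)$, and apply \eqref{eq:unramified}.
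\end{proof}

For $v\in S_0$, let $\ff_v$ be the local section supported on $P(F_v)\iota(G(F_v)\times1)$ with $\ff_v^{(s)\flat}=e_v$. For $v\notin S$, put $\ff_v^{(s)}\coloneqq|\cdot|^{r+s}$. We obtain a section $\ff\coloneqq\otimes_v\ff_v$ independent of $\fn$. It satisfies $\ff^{(0)}(1)\neq0$, as $e_v(1)=\int|e_v|^2>0$. When $\Sigma=\{\fp\}$, we define $\ff_1$ and $\ff_2$ by replacing $\ff_\fp$ with $\ff_{1,\fp}$ and $\ff_{2,\fp}$.

Choose a place of $E$ above $\fq$. Let $t_\fn$ be the idele equal to $\varpi_\fq^{-k}$ there and to $1$ elsewhere, and put $a\coloneqq m(t_\fn)$. Since $\fq$ is odd, we may identify $(G^\Box(F_\fq),K^\Box_\fq)$ with $(\GL_{2n}(F_\fq),\GL_{2n}(O_{F_\fq}))$ so that $P$ is block upper triangular and $a=\diag(\varpi_\fq^{-k}1_n,1_n)$.

Let $h$ be a real-valued element of the spherical Hecke algebra of $G$ away from $S\cup\{\fq\}$ such that $h(y^{-1})=h(y)$. It will be chosen in Section \ref{ss:moments}. For a function $\phi$ on $G^\Box(\A)$, put $(\phi*h)(x)\coloneqq\int h(y)\phi(x\iota(y,1))\rd y$.

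\begin{definition}
For a section $f$, we define an operator $\cK_f(s)$ on $L^2([G])$, holomorphic at $s=0$, by
\[
(\cK_f(s)\varphi)(g_2)\coloneqq\int_{[G]}\Eis\bigl(\iota(g_1,g_2)a,f^{(s)}*h\bigr)\varphi(g_1)\rd g_1.
\]
\end{definition}

Write $\cA(\fn)=\cA^{\mathrm{new}}\oplus\cA^{\mathrm{old}}$, where $\cA^{\mathrm{new}}$ is the sum of the isotypic parts for $\pi\in\cF(\fn)$ and $\cA^{\mathrm{old}}$ is the sum of the others. Thus $\cA^{\mathrm{old}}=0$ if $\Sigma$ is empty.

\begin{lem}\label{le:spectral}
The operator $\cK_\ff(s)$ kills $\cA(\fn)^\perp$ and preserves each isotypic part of $\cA(\fn)$. Moreover:
\begin{enumerate}
\item If $\pi\in\cF(\fn)$ and $\ord(\pi)\geq2$, then $\cK_\ff(0)$ and $\cK'_\ff(0)$ vanish on the $\pi$-isotypic part.
\item If $\Sigma=\{\fp\}$, then $\cK_\ff(0)$ vanishes on $\cA^{\mathrm{old}}$, and $\|\cK'_\ff(0)|_{\cA^{\mathrm{old}}}\|\ll\|\cK_{\ff_1}(0)\|+\|\cK_{\ff_2}(0)\|$.
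\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:orbit}, for $\RE s$ large the operator $\cK_\ff(s)$ is the action of the function $g\mapsto(\ff^{(s)}*h)(\iota(g,1)a)$ in the right regular representation. Since $aK^\Box_\fq a^{-1}$ contains $\iota(K_\fq(\fn)\times K_\fq(\fn))$, this function is invariant on both sides under the idempotent that defines $\cA(\fn)$. This gives the first assertion.

By \eqref{eq:unramified} and meromorphic continuation, the operator on the $\pi$-isotypic part is
\[
\widehat h(\pi)\cdot\frac{L^{S\cup\{\fq\}}(s+\frac12,\pi)}{b^{S\cup\{\fq\}}(s)}\cdot Z(s,\ff_\fq(\,\cdot\,a),\pi_\fq)\otimes\bigotimes_{v\in\Sigma}Z(s,\ff_v,\pi_v),
\]
where $\widehat h(\pi)$ is the eigenvalue of $h$ and superscripts indicate omitted Euler factors. Local $L$-factors have no zeros, and $L(1,\chi_{E/F})\neq0$. Hence for $\pi\in\cF(\fn)$ this operator, divided by $L(s+\frac12,\pi)$, is holomorphic at $0$. This proves (1).

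If $\pi$ contributes to $\cA^{\mathrm{old}}$, then by Lemma \ref{le:almost}(2) the same operator is $(1-q_\fp^{-2s})c(s)$ times the $\pi$-component of $\cK_{\ff_1}(s)$ or of $\cK_{\ff_2}(s)$, up to a unitary equivalence independent of $s$. Those two operators are holomorphic at $0$, so we obtain (2).
\end{proof}

For $v\notin S$ and $b\in G^\Box(F_v)$, define the averaging operator
\[
(T_b\phi)(x)\coloneqq\int_{K_v^\Box}\int_{K_v^\Box}\phi(xk_1bk_2)\rd k_1\rd k_2.
\]
On the $K^\Box_v$-invariants of $\mathrm I(s)$, it acts by $\lambda_b(s)\coloneqq\int_{K_v^\Box}|k_1b|^{r+s}\rd k_1$. We have $\lambda_b(r)=1$ and $\lambda_b(s)=\lambda_b(-s)=\lambda_{b^{-1}}(s)$. As $N^{-n}\leq|k_1a|\leq N^n$ for $k_1\in K^\Box_\fq$, we also have
\begin{equation}\label{eq:eigenvalue}
|\lambda_a(r+u)|\leq N^{n|u|}.
\end{equation}

\begin{lem}\label{le:cover}
For every continuous function $\phi\geq0$ on $[G^\Box]$ that is right invariant under $K^\Box_\fq$,
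\[
\int_{[G\times G]}\phi(\iota(g)a)\rd g\ll\int_{[G\times G]}(T_a\phi)(\iota(g))\rd g.
\]
\end{lem}

\begin{proof}
The group $K'\coloneqq K^\Box_\fq\cap aK^\Box_\fq a^{-1}$ is the stabilizer of $W^\Delta$ modulo $\fn$, so its index in $K^\Box_\fq$ is $\ll N^{n^2}$. The value $(T_a\phi)(x)$ is the mean of $\phi(xk_1a)$ over $k_1\in K^\Box_\fq/K'$. The cosets $\iota(y,1)K'$ with $y\in K_\fq/K_\fq(\fn)$ are distinct, and there are $\gg N^{n^2}$ of them. By positivity, $\int_{K_\fq}\phi(x\iota(y,1)a)\rd y\ll(T_a\phi)(x)$. Now integrate over $x\in\iota([G\times G])$.
\end{proof}

\section{Growth of Siegel Eisenstein series}\label{ss:growth}

In this section, we approximate Eisenstein series near $s=0$ and near $s=r$ by their leading terms, keeping track of right translations.

Choose a basis of $W^\Delta$ and the dual basis of $W^\nabla$. For $1\leq m\leq n$, let $Q_m$ be the stabilizer of the span $X_m$ of the first $m$ basis vectors of $W^\Delta$. Then $Q_n=P$, and $P_0\coloneqq\bigcap_mQ_m$ is a Borel subgroup. Let $\delta$ be its modulus character, extended to a right $K^\Box$-invariant function. For $t>0$, let $z_m(t)$ be the element of the connected split center of the Levi factor of $Q_m$, embedded diagonally at the archimedean places, with $|z_m(t)|=t^m$. Then $\delta(z_m(t))=t^{m(2n-m)}$.

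Fix a Siegel set $\fS$ with $G^\Box(\A)=G^\Box(F)\fS$. It consists of the elements
\[
x=p\,z_1(t_1)\cdots z_n(t_n)\,k_1,
\]
where $p$ lies in a fixed compact subset of $P_0(\A)^1$ containing $1$, each $t_m$ is at least a fixed $t_0\in(0,1]$, and $k_1\in K^\Box$. Put $\Xi(x)\coloneqq\sup_{\gamma\in G^\Box(F)}\delta(\gamma x)$. By reduction theory, $\Xi\asymp\delta$ on $\fS$. It follows that $\Xi^\theta\in L^1([G^\Box])$ for $\theta<1$, and that
\begin{equation}\label{eq:height}
\max\{1,|x|^n\}\ll\Xi(x)\qquad(x\in\fS).
\end{equation}
For all $x,g\in G^\Box(\A)$, we have $|xg|\ll\|g\|^A|x|$ and $\Xi(xg)\ll\|g\|^A\Xi(x)$.

\begin{lem}\label{le:growth}
There is $\eta>0$, depending only on $n$, such that the following hold for $x\in\fS$.
\begin{enumerate}
\item For every section $f$, uniformly for $s$ in a neighborhood of $0$,
\[
\Eis(x,f^{(s)})-f_+^{(s)}(x)-f_-^{(s)}(x)\ll_f\Xi(x)^{1/2-\eta}.
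\]
\item For every $\phi\in\mathrm I(r+u)$ with $0<|u|\leq\frac1{4n}$, we have $\Eis(x,\phi)-\phi(x)\ll_\phi\Xi(x)^{1-\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbits of $Q_m$ on Lagrangians $U$ are indexed by $j=m-\dim(U\cap X_m)\in\{0,\dots,m\}$. Accordingly, the constant term of $\Eis(\cdot,f^{(s)})$ along $Q_m$ is a sum of $m+1$ terms. Left translation by $z_m(t)$ multiplies the $j$-th term by $t$ to the power
\[
(m-2j)(r+s)+j(n-m)+j^2=mr+(m-2j)s-j(m-j)\eqqcolon e_{m,j}(s).
\]
On the left-hand side, the first summand comes from the inducing character and the other two from the Jacobian of the unipotent integration. For $m=n$, the terms with $j=0$ and $j=n$ are $f_+^{(s)}$ and $f_-^{(s)}$. We have
\begin{align*}
e_{m,j}(0)-\tfrac12m(2n-m)&=-\tfrac12m(n-m)-j(m-j),\\
e_{m,j}(r)-m(2n-m)&=-m(n-m)-j(n+m-j).
\end{align*}
The first number is at most $-\frac12$ unless $(m,j)$ is $(n,0)$ or $(n,n)$. The second is at most $-1$ unless $(m,j)=(n,0)$.

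Let $\psi$ be the difference to be estimated, divided by $\delta^{1/2}$ in case (1) and by $\delta$ in case (2). In case (1), assume $|s|\leq\frac1{4n}$. The subtracted functions equal their own constant terms. They cancel the exceptional terms for $m=n$, and their exponents for $m<n$ are among the $e_{m,j}$. Hence, for every standard parabolic subgroup $Q\subseteq Q_m$ and every $y$, the sequence $i\mapsto\psi_Q(z_m(2^i)y)$ of constant terms satisfies a linear recurrence of order at most $n+1$, whose characteristic roots have absolute value at most $2^{-1/4}$. The recurrence persists by continuity at the points $s$ where individual terms have poles. Therefore
\begin{equation}\label{eq:recurrence}
\psi_Q(z_m(2^i)y)\ll_n2^{-i/8}\max_{0\leq i'\leq n}|\psi_Q(z_m(2^{i'})y)|\qquad(i\geq0).
\end{equation}

Now take $x\in\fS$ and put $\tau\coloneqq\max_mt_m$. We may assume $\tau\geq2$. For a small $\theta>0$, put $J\coloneqq\{m\mid t_m\geq\tau^\theta\}$ and $Q\coloneqq\bigcap_{m\in J}Q_m$. By \cite[Lemma~I.2.10]{MW95}, on a Siegel set, a function of uniform moderate growth differs from its constant term along $Q_m$ by $O(\tau^At_m^{-B})$ for every $B$. Here $A$ is independent of $B$, and the bound is uniform in bounded families. Taking the constant terms along $Q_m$ for $m\in J$ one after another, we get $\psi(x)-\psi_Q(x)\ll_\theta\tau^{-1}$.

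Write $x=\prod_{m\in J}z_m(2^{i_m})\cdot y$ with $i_m\coloneqq\lfloor\log_2t_m\rfloor$. Then $\|y\|\ll\tau^{A\theta}$. Applying \eqref{eq:recurrence} for each $m\in J$, and then moderate growth, we get $\psi_Q(x)\ll\tau^{-1/8+A\theta}$. For $\theta$ small, we conclude that $\psi(x)\ll\tau^{-1/16}$. Since $\delta(x)\ll\tau^{n^3}$, the lemma holds with $\eta=1/(16n^3)$.
\end{proof}

\begin{proposition}\label{pr:translate}
Let $f$ be a section. Uniformly for $s$ near $0$, $x\in\fS$ and $g\in G^\Box(\A)$, we have
\[
\Eis(xg,f^{(s)})=f_+^{(s)}(xg)+f_-^{(s)}(xg)+O\bigl(\|g\|^A\Xi(x)^{1/2-\eta}\bigr).
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{le:growth}(2) to $\phi=|\cdot|^{n+u}$ with $u=\frac1{4n}$. This Eisenstein series converges and has positive terms, so
\begin{equation}\label{eq:second}
|\gamma y|^n\ll\Xi(y)^{1-\eta}\qquad\text{for }y\in\fS\text{ and }\gamma\in G^\Box(F),\ \gamma\notin P(F).
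\end{equation}
Choose $\gamma\in G^\Box(F)$ with $x'\coloneqq\gamma xg\in\fS$. Then $\Xi(x')\ll\|g\|^A\Xi(x)$. So Lemma \ref{le:growth}(1) at $x'$ gives the desired formula with $f^{(s)}_\pm(x')$ in place of $f^{(s)}_\pm(xg)$. If $\gamma\in P(F)$, these are equal.

Otherwise, we apply \eqref{eq:second} to $\gamma^{-1}x'=xg$ and to $\gamma x=x'g^{-1}$. It shows that $|xg|^n$ and $|x'|^n$ are both $\ll\|g\|^A\Xi(x)^{1-\eta}$. As $f^{(s)}_\pm(y)\ll\max\{1,|y|\}^{r+|s|}$, all four values $f^{(s)}_\pm(x')$ and $f^{(s)}_\pm(xg)$ are $\ll\|g\|^A\Xi(x)^{1/2-\eta/4}$ for $s$ small. They are absorbed by the error term.
\end{proof}

\section{Hecke averages of a product of Eisenstein series}\label{ss:hecke}

In this section, we evaluate $T_a$ on a product of two translated Eisenstein series. The error term saves a power of $N$ and is polynomial in the translations.

Let $G^1$ be the derived group of $G^\Box$, and put $(\Av\phi)(x)\coloneqq\int_{[G^1]}\phi(yx)\rd y$. This is the conditional expectation onto the functions of $\det x$, and it commutes with right translations. Denote by $L^p_0$ its kernel in $L^p([G^\Box])$. Fix an inert place $v_1\notin S$.

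\begin{lem}\label{le:gap}
Let $1<p\leq2$. The operator norm of $T_a$ on $L^p_0$ is $O(N^{-\eta})$, with $\eta$ depending on $p$. Moreover, there is $b\in G^\Box(F_{v_1})$ such that the operator norm of $T_b$ on $L^p_0$ is at most $\frac12$.
\end{lem}

\begin{proof}
Let $v\notin S$. By strong approximation, $L^2_0$ has no nonzero vector fixed by $G^1(F_v)$. This group has rank at least $n\geq2$. So by \cite[Theorem~1.1]{Oh02}, at a dominant element $b$ of the split torus, the matrix coefficients of $K_v^\Box$-fixed unit vectors of $L^2_0$ are bounded by the Harish-Chandra function of $\mathrm{PGL}_2(F_v)$ at $\diag(\alpha(b),1)$, where $\alpha$ is the highest root. For $b=a$, the bound is at most $(k+1)N^{-1/2}\ll N^{-1/3}$. For $v=v_1$, it tends to $0$ as $b\to\infty$. On $L^1$, the operator $T_b(1-\Av)$ has norm at most $2$. Both assertions now follow by Riesz--Thorin interpolation.
\end{proof}

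Let $f$ and $f'$ be sections, and let $s,s'$ be near $0$ with $s\neq\pm s'$. For $g,g'\in G^\Box(\A^S)$ and signs $\epsilon,\epsilon'$, put
\[
\phi_{\epsilon\epsilon'}(x)\coloneqq f_\epsilon^{(s)}(xg)\,f'^{(s')}_{\epsilon'}(xg').
\]
This function belongs to $\mathrm I(r+\epsilon s+\epsilon's')$. We define the regularized product
\[
\Phi_{g,g'}(x)\coloneqq\Eis(xg,f^{(s)})\Eis(xg',f'^{(s')})-\sum_{\epsilon,\epsilon'}\Eis(x,\phi_{\epsilon\epsilon'}).
\]

\begin{proposition}\label{pr:equidistribution}
Let $\Omega\subseteq G^\Box(\A)$ be a fixed compact set. Suppose that $g$ and $g'$ have trivial components at $\fq$ and $v_1$. Uniformly for $x\in\Omega$ and for $s,s'$ near $0$ with $s\neq\pm s'$, we have
\[
(T_a\Phi_{g,g'})(x)\ll(\|g\|\|g'\|)^AN^{-\eta}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{pr:translate} and \eqref{eq:height}, for arbitrary $g,g'$ and for $x\in\fS$ we have
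\begin{equation}\label{eq:product}
\Eis(xg,f^{(s)})\Eis(xg',f'^{(s')})-\sum_{\epsilon,\epsilon'}\phi_{\epsilon\epsilon'}(x)\ll(\|g\|\|g'\|)^A\Xi(x)^{1-\eta},
\end{equation}
provided that $s$ and $s'$ are small enough. Together with Lemma \ref{le:growth}(2), this shows that $\Phi_{g,g'}\in L^p([G^\Box])$ for a fixed $p\in(1,2]$, although it does not yet bound the norm. We claim that
\begin{itemize}
\item[(a)] $\Phi_{g,g'}\in L^p_0$;
\item[(b)] $\|\Phi_{g,g'}\|_{L^p}\ll(\|g\|\|g'\|)^A$.
\end{itemize}

Granting the claims, we finish the proof. By the Leibniz rule, an archimedean derivative of $\Phi_{g,g'}$ is a sum of regularized products formed from derivatives of $f$ and $f'$, which are again sections. So (a), (b) and Lemma \ref{le:gap} bound the $L^1$-norm of any fixed derivative of $T_a\Phi_{g,g'}$ by $O((\|g\|\|g'\|)^AN^{-\eta})$. This function is right invariant under a subgroup of index $\ll(\|g\|\|g'\|)^A$ in the finite part of $K^\Box$. The Sobolev inequality on a neighborhood of $\Omega$, in which we lose this index as a factor, gives the proposition.

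For (a), let $\chi$ be a character of $[\mathrm U(1)]$. For $y,y'\in G^\Box(F_{v_1})$, put
\[
\ell(y,y')\coloneqq\int_{[G^\Box]}\Phi_{gy,g'y'}(x)\chi(\det x)\rd x.
\]
We must show that $\ell(1,1)=0$; suppose not. The function $\ell$ is right $K^\Box_{v_1}$-invariant in each variable, and $\ell(y''y,y''y')=\chi(\det y'')^{-1}\ell(y,y')$. So $\chi\circ\det$ is trivial on $K^\Box_{v_1}$, hence on $G^\Box(F_{v_1})$ since $v_1$ is inert. Thus $\ell(y,1)=\ell(1,y^{-1})$. Averaging over $y\in K^\Box_{v_1}bK^\Box_{v_1}$ gives $\lambda_b(s)=\lambda_{b^{-1}}(s')=\lambda_b(s')$ for every $b$. So $\mathrm I(s)$ and $\mathrm I(s')$ have the same Satake parameter at $v_1$. That of $\mathrm I(s)$ is the multiset $\{q_{v_1}^{\pm2s+n+1-2i}\mid1\leq i\leq n\}$. Comparing the two largest entries, we find $s=\pm s'$, a contradiction.

For (b), take $b$ as in Lemma \ref{le:gap} and put
\[
\cD\coloneqq\prod_{\epsilon,\epsilon'}\bigl(T_b-\lambda_b(r+\epsilon s+\epsilon's')\bigr).
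\]
Since $\lambda_b(r)=1$, the four scalars have absolute value at least $\frac34$ for small $s,s'$. So $\cD$ is invertible on $L^p_0$, with inverse of norm at most $4^4$. On the other hand, $\cD$ kills every $\phi_{\epsilon\epsilon'}$ and every $\Eis(\cdot,\phi_{\epsilon\epsilon'})$. Therefore $\cD\Phi_{g,g'}$ is the image under $\cD$ of the left-hand side of \eqref{eq:product}, viewed as a function on $G^\Box(\A)$. The operator $\cD$ integrates right translations by $y$ against a measure of bounded mass on a fixed compact set. Using \eqref{eq:product} for the pairs $(yg,yg')$, we get $\cD\Phi_{g,g'}\ll(\|g\|\|g'\|)^A\Xi^{1-\eta}$ on $\fS$. In view of (a), this proves (b).
\end{proof}

\section{Mollified moments}\label{ss:moments}

In this section, we choose $h$ and estimate the trace and the Hilbert--Schmidt norm of $\cK_f(s)$. Put $\cL\coloneqq\log N$ and $R\coloneqq N^\vartheta$, where $\vartheta\in(0,\frac14]$ is fixed and small. We assume that $N$ is large.

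Let $\cP$ be the set of split places $v\notin S\cup\{\fq\}$ with $q_v$ greater than a fixed large constant. For a split place $v\notin S$, let $h_v$ be $q_v^{(1-n)/2}$ times the characteristic function of the union of the two double cosets $K_v\diag(\varpi_v^{\pm1},1,\dots,1)K_v$. Its Satake transform is $\widehat h_v=\sum_{i=1}^n(\alpha_i+\alpha_i^{-1})$. Fix a real smooth function $\rho$ supported in $[-1,1]$ with $\rho(0)=0$ and $\rho'(0)=-1$. We take
\[
h\coloneqq\sum_\fm\frac{\mu(\fm)}{(\Nm\fm)^{1/2}}\,\rho\Bigl(\frac{\log\Nm\fm}{\log R}\Bigr)\prod_{v\mid\fm}h_v,
\]
where $\fm$ runs over the squarefree products of places in $\cP$, $\mu$ is the M\"obius function, and the product is taken in the Hecke algebra. For a section $f$, the function $f^{(s)}*h$ is a linear combination of right translates of $f^{(s)}$ by elements $\iota(y,1)$ of height $\ll R^A$ with trivial components outside $\cP$. The absolute values of the coefficients have sum $\ll R^A$.

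For $g\in G(\A^S)$, put $\gamma_w(g)\coloneqq|\iota(g,1)|^{r+w}$, and define
\[
B_1(w)\coloneqq(\gamma_w*h)(1),\qquad B_2(w,w')\coloneqq\int_{G(\A^S)}(\gamma_w*h)(g)\,(\gamma_{w'}*h)(g)\rd g.
\]
The last integral converges absolutely for $\RE(w+w')>0$, by \eqref{eq:orbit} and the convergence of the Eisenstein series.

\begin{lem}\label{le:euler}
In the region $|w|,|w'|<3/\cL$, the following hold.
\begin{enumerate}
\item We have $B_1(w)=c_\fn\cL^{-1}+O(\cL^{-2})$, where $c_\fn$ is independent of $w$ and $|c_\fn|\asymp1$.
\item The function $B_2$ continues meromorphically, and $B_2(w,w')\ll\cL^{-3}|w+w'|^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\notin S$, let $\mu_v$ be the spherical Plancherel measure of $G(F_v)$, a probability measure on the tempered Satake parameters. Write the function \eqref{eq:unramified} at $s=w$ as $1+\beta_w$. It is smooth on the support of $\mu_v$ for $\RE w>-\frac12$. By continuation of the inversion formula, it is the spherical transform of the $v$-component of $\gamma_w$ in this whole range. Evaluating at $g=1$ gives $\int\beta_w\rd\mu_v=0$. For $|w|\leq0.01$, we have $\beta_w\ll q_v^{-0.98}$ if $v$ is inert, and
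\[
\beta_w=\widehat h_vq_v^{-1/2-w}+O(q_v^{-0.98})
\]
if $v$ is split. In the split case, $\int\widehat h_v\rd\mu_v=h_v(1)=0$ and $\int\widehat h_v^2\rd\mu_v=\int h_v(g)^2\rd g=2+O(q_v^{-1})$.

Write $\rho(x)=\int_\R\tilde\rho(t)e^{-(1+it)x}\rd t$ with $\tilde\rho$ a Schwartz function. Put $z\coloneqq(1+it)/\log R$, and define $z'$ from $t'$ in the same way. Note that $\RE(w+z)\geq1/\cL$, which makes the sums over $\fm$ below absolutely convergent. We shall use the bound
\begin{equation}\label{eq:zeta}
\zeta_E(1+w+z)^{-1}\ll(1+|t|)^2\cL^{-1}.
\end{equation}
When $|w+z|$ is less than a small constant, it follows from the pole of $\zeta_E$. Otherwise $1+|t|\gg\cL$, and it follows from the trivial bound $O(\cL)$.

For (1), summing over $\fm$ gives $B_1(w)=\int\tilde\rho(t)\prod_{v\in\cP}B_{1,v}\rd t$, where
\[
B_{1,v}=\int(1+\beta_w)(1-\widehat h_vq_v^{-1/2-z})\rd\mu_v=1-2q_v^{-1-w-z}+O(q_v^{-5/4}).
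\]
This estimate holds for $|w|\leq0.01$ and $\RE z\geq-0.01$. Thus $\prod_vB_{1,v}=C_1(w,z)/\zeta_E(1+w+z)$, with $C_1$ holomorphic and bounded in that region. Since the places of $\cP$ are large, $|C_1(0,0)|\asymp1$. By Taylor expansion for $|t|\leq\cL^{1/2}$, and the trivial bound otherwise,
\[
\prod_{v\in\cP}B_{1,v}=\frac{C_1(0,0)}{\operatorname{Res}_{s=1}\zeta_E(s)}\,(w+z)+O\bigl((1+|t|)^6\cL^{-2}\bigr).
\]
Now $\int\tilde\rho(t)(w+z)\rd t=w\rho(0)-\rho'(0)/\log R=1/(\vartheta\cL)$, and (1) follows.

For (2), suppose first that $\RE(w+w')>0$. All the transforms involved are invariant under passing to the contragredient. So the Plancherel formula gives
\[
B_2(w,w')=\iint\tilde\rho(t)\tilde\rho(t')\prod_{v\notin S}B_{2,v}\rd t\rd t',
\]
where, for $v\in\cP$,
\begin{align*}
B_{2,v}&=\int(1+\beta_w)(1+\beta_{w'})(1-\widehat h_vq_v^{-1/2-z})(1-\widehat h_vq_v^{-1/2-z'})\rd\mu_v\\
&=1+\frac2{q_v}\bigl(q_v^{-w-w'}+q_v^{-z-z'}-q_v^{-w-z}-q_v^{-w-z'}-q_v^{-w'-z}-q_v^{-w'-z'}\bigr)+O(q_v^{-5/4}).
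\end{align*}
For $v\notin\cP$, the last two factors of the integrand are absent. Hence $B_{2,v}=1+O(q_v^{-5/4})$ for inert $v$, and $B_{2,v}\ll1$ at the boundedly many remaining places. Therefore
\[
\prod_{v\notin S}B_{2,v}=C_2\cdot\frac{\zeta_E(1+w+w')\,\zeta_E(1+z+z')}{\prod_{x\in\{w,w'\}}\prod_{y\in\{z,z'\}}\zeta_E(1+x+y)},
\]
with $C_2$ holomorphic in all four variables and bounded. This gives the continuation. The numerator is $\ll|w+w'|^{-1}\cL$, and \eqref{eq:zeta} applies to each of the four factors of the denominator. This proves (2).
\end{proof}

\begin{proposition}\label{pr:first}
Suppose that $\vartheta$ is small enough. There is $j\in\{0,1\}$, independent of $\fn$, such that the $j$-th derivative of $\cK_\ff$ satisfies
\[
|\tr\cK_\ff^{(j)}(0)|\gg N^{nr}\cL^{j-1}.
\]
\end{proposition}

\begin{proof}
We have $\tr\cK_\ff(s)=\int_{[G]}\Eis(\iota(g,g)a,\ff^{(s)}*h)\rd g$, where $g$ may be taken in a fixed compact set. Since $|t_\fn|_E=N$, we can write $a=m(\xi)z_n(N)m(t')$ with $\xi\in E^\times$ and $t'$ in a fixed compact set. Apply Proposition \ref{pr:translate} at the point $z_n(N)\in\fS$, where $\Xi\asymp N^{n^2}=N^{2nr}$, with the translations $m(t')\iota(g,g)\iota(y,1)$. We obtain
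\[
\tr\cK_\ff(s)=\sum_{\epsilon=\pm}\ff_\epsilon^{(s)}(1)\,N^{n(r+\epsilon s)}B_1(\epsilon s)+O(R^AN^{nr-\eta}).
\]
Put $\alpha_\pm\coloneqq\ff^{(0)}_\pm(1)$. These numbers are independent of $\fn$, and $\alpha_+\neq0$. For small $\vartheta$ and $|s|\leq1/\cL$, Lemma \ref{le:euler}(1) gives
\[
\tr\cK_\ff(s)=c_\fn N^{nr}\cL^{-1}\bigl(\alpha_+N^{ns}+\alpha_-N^{-ns}+O(\cL^{-1})\bigr).
\]
By Cauchy's formula,
\[
\tr\cK_\ff^{(j)}(0)=c_\fn n^jN^{nr}\cL^{j-1}\bigl(\alpha_++(-1)^j\alpha_-+O(\cL^{-1})\bigr).
\]
At least one of $\alpha_++\alpha_-$ and $\alpha_+-\alpha_-$ is nonzero, and we choose $j$ accordingly.
\end{proof}

\begin{proposition}\label{pr:second}
Let $f$ be a section, and suppose that $\vartheta$ is small enough in terms of $f$. Then $\|\cK_f^{(j)}(0)\|\ll\cL^{j-1}$ for $j=0,1$.
\end{proposition}

\begin{proof}
Let $f'$ be the section $s\mapsto\overline{f^{(\bar s)}}$, and put
\[
\Psi(s,s')\coloneqq\int_{[G\times G]}T_a\bigl(\Eis(\cdot,f^{(s)}*h)\Eis(\cdot,f'^{(s')}*h)\bigr)(\iota(g))\rd g.
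\]
This function is holomorphic in a neighborhood of $(0,0)$ independent of $\fn$. The Hilbert--Schmidt norm is the $L^2$-norm of the kernel. So Lemma \ref{le:cover} gives
\[
\|\cK^{(j)}_f(0)\|^2\ll(\partial_s^j\partial_{s'}^j\Psi)(0,0).
\]
By Cauchy's formula, it suffices to show that $\Psi(s,s')\ll\cL^{-2}$ when $|s|=1/\cL$ and $|s'|=2/\cL$.

Expand both copies of $h$ and apply Proposition \ref{pr:equidistribution} to each term. This gives
\[
\Psi(s,s')=\sum_{\epsilon,\epsilon'}\lambda_a(r+\epsilon s+\epsilon's')\int_{[G\times G]}\Eis\bigl(\iota(g),(f_\epsilon^{(s)}*h)(f'^{(s')}_{\epsilon'}*h)\bigr)\rd g+O(R^AN^{-\eta}).
\]
When $\RE(\epsilon s+\epsilon's')>0$, the integral unfolds by \eqref{eq:orbit} to an integral over $G(\A)$, which equals
\begin{equation}\label{eq:unfolded}
B_2(\epsilon s,\epsilon's')\int_{G(F_S)}f_\epsilon^{(s)}(\iota(g,1))\,f'^{(s')}_{\epsilon'}(\iota(g,1))\rd g.
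\end{equation}
The integral in \eqref{eq:unfolded} is independent of $\fn$, and it is holomorphic near $(0,0)$. Indeed, the archimedean factors of $G(F_S)$ are compact. At a finite place, consider the Cartan double coset of a torus element whose coordinates have absolute values $t_i^{\pm1}$ with $t_i\geq1$. It has volume $\ll\prod_it_i^{n-1}$, while $|\iota(g,1)|\asymp\prod_it_i^{-1}$ on it. So $|\iota(g,1)|^{n+u}$ is integrable for $\RE u>-1$.

By continuation, \eqref{eq:unfolded} is valid on our two circles, where $1/\cL\leq|s\pm s'|\leq3/\cL$. By \eqref{eq:eigenvalue} and Lemma \ref{le:euler}(2), each of the four terms is $O(\cL^{-2})$. So is the error term when $\vartheta$ is small.
\end{proof}

\section{Consequences for central zeros and Chow groups}\label{ss:consequences}

In this section, we prove the three theorems of the introduction.

\begin{lem}\label{le:sign}
For $\pi\in\cF(\fn)$, we have $\ord(\pi)\geq0$ and
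\[
(-1)^{\ord(\pi)}=\varepsilon(\tfrac12,\pi)=(-1)^{|\Sigma|}\prod_{v\in S_0\text{ nonsplit}}\omega_{\pi_v}(-1)\,\varepsilon(\tfrac12,\pi_v),
\]
where $\omega_{\pi_v}$ is the central character.
\end{lem}

\begin{proof}
The function $L(s,\pi)=L(s,\pi^\vee)$ is holomorphic at $\frac12$ and satisfies $L(s,\pi)=\varepsilon(s,\pi)L(1-s,\pi^\vee)$; see \cite{LR05} and \cite[Section~9]{Yam14}. Since $\prod_v\omega_{\pi_v}(-1)=1$, the root number is the product of $\omega_{\pi_v}(-1)\varepsilon(\frac12,\pi_v)$ over all places.

At a split place, the epsilon factor is the product of the Godement--Jacquet factors of $\pi_v$ and $\pi_v^\vee$. Its central value is $\omega_{\pi_v}(-1)$, so the contribution is $1$. At an inert place outside $S_0$, we have $\omega_{\pi_v}(-1)=1$. By \cite[Theorem~5.8]{Liu22}, the local root number there is $1$ if $v\notin\Sigma$ and $-1$ if $v\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
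Fix $\vartheta$ so that Proposition \ref{pr:first} holds, and so that Proposition \ref{pr:second} holds for $\ff$ and, when $\Sigma=\{\fp\}$, for $\ff_1$ and $\ff_2$. Take $j$ as in Proposition \ref{pr:first}. Let $\cK^{\mathrm{new}}$ and $\cK^{\mathrm{old}}$ be the restrictions of $\cK_\ff^{(j)}(0)$ to $\cA^{\mathrm{new}}$ and $\cA^{\mathrm{old}}$.

By Lemma \ref{le:spectral}(2) and Proposition \ref{pr:second}, we have $\cK^{\mathrm{old}}=0$ if $j=0$, and $\|\cK^{\mathrm{old}}\|\ll\cL^{-1}$ if $j=1$. In both cases,
\[
|\tr\cK^{\mathrm{old}}|\leq(\dim\cA(\fn))^{1/2}\|\cK^{\mathrm{old}}\|\ll N^{nr}\cL^{j-2}.
\]
Hence $|\tr\cK^{\mathrm{new}}|\gg N^{nr}\cL^{j-1}$ by Proposition \ref{pr:first}, while $\|\cK^{\mathrm{new}}\|\ll\cL^{j-1}$ by Proposition \ref{pr:second}. The Cauchy--Schwarz inequality gives
\[
\rank\cK^{\mathrm{new}}\geq\frac{|\tr\cK^{\mathrm{new}}|^2}{\|\cK^{\mathrm{new}}\|^2}\gg N^{n^2}.
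\]
By Lemma \ref{le:spectral}(1), this rank is at most the sum of $d_\fn(\pi)$ over $\pi\in\cF(\fn)$ with $\ord(\pi)\leq1$. This proves (1).

In the situation of (2), each local factor in Lemma \ref{le:sign} depends only on $e_v$. In the unramified alternative, it equals $1$ by \cite[Theorem~5.8]{Liu22}. So (2) follows from that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:simple}]
For unramified data, only the archimedean places contribute to $\varepsilon_0$. There $\pi_v$ is trivial, and its root number is a sign determined by its $L$-parameter \cite{LR05}, hence the same at every archimedean place. The number of these places is even, because $1=\prod_v\chi_{E/F,v}(-1)=(-1)^{[F:\Q]}$. Thus $\varepsilon_0=1$, and $\ord(\pi)$ is odd for every $\pi\in\cF(\fn)$. We conclude by Theorem \ref{th:general}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chow}]
Take unramified data in which $S_0$ consists of $v_0$, the archimedean places and the $2$-adic places. As $U_{v_0}$ is small, it fixes a nonzero vector in some supercuspidal representation. Let $e_{v_0}$ be the component, in the Bernstein block of that representation, of the projector to the $U_{v_0}$-invariants. At the other finite places of $S_0$, take the projector to the $K_v$-invariants.

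Let $\pi\in\cF(\fn)$ satisfy $\ord(\pi)=1$. Its base change to $\GL_n(\A_E)$ \cite[Corollaire~5.3]{Lab11} has a supercuspidal component, hence is cuspidal. For such a parameter, every member of the global packet is automorphic with multiplicity one, both on $G$ and on the quasi-split group $\mathrm U(r,r)$; see \cite[Theorem~1.7.1]{KMSW} and \cite[Theorem~2.5.2]{Mok15}. The two groups are isomorphic at all finite places. So there is a cuspidal representation $\pi'$ of $\mathrm U(r,r)$ with the same finite part as $\pi$, whose archimedean components are the holomorphic discrete series with the infinitesimal character of the trivial representation. The archimedean $L$-factors of $\pi$ and $\pi'$ are regular at $\frac12$, so $L(s,\pi')$ has a simple zero there.

The representation $\pi'$ satisfies \cite[Assumption~1.3]{LL22}, where it is noted that temperedness is automatic. It is almost unramified exactly at $\fp$, and $r[F:\Q]+1$ is odd. In this situation, \cite[Theorem~1.5(2)]{LL22} asserts that the theta lifting $\tilde\pi$ of its finite part to the unitary group of $V$ embeds in the direct limit of the groups $\CH^r(\cdot)^0_\C$ over all levels. That theorem assumes \cite[Hypothesis~6.6]{LL21} and a modularity hypothesis; the latter is proved in \cite{Rau26}.

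At inert places, $\tilde\pi_v$ has a nonzero vector fixed by the level of $X_\fn$, and its Satake parameter determines $\pi_v$, by \cite[Theorem~6.2 and Proposition~3.4]{Liu22}. Here we use that inert places have odd residue characteristic. At split places, $\tilde\pi_v$ is $\pi_v$ or its contragredient, according to the identifications with $\GL_n(F_v)$ \cite{Min08}. Hence distinct $\pi$ give distinct irreducible representations $\tilde\pi$, and the invariants of $\tilde\pi$ under the level of $X_\fn$ have dimension at least $d_\fn(\pi)$. By Theorem \ref{th:simple},
\[
\dim\CH^r(X_\fn)^0_\C\geq\sum_{\pi\in\cF(\fn),\ \ord(\pi)=1}d_\fn(\pi)\gg N^{n^2}.
\]
Since $\vol(X_\fn(\C))\ll[K_\fq:K_\fq(\fn)]\leq N^{n^2}$, the theorem follows.
\end{proof}

\end{document}
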